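\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcdim}{lc.dim}\DeclareMathOperator{\projdim}{projdim}

\begin{document}
\begin{center}
{\large\bf A rank version of the Intersection Theorem for DG-modules and matrix factorizations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

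\bigskip
\centerline{\bf Abstract}
\noindent
Let $A$ be a commutative noetherian local DG-ring. We prove an Intersection Theorem for DG-modules in which the squared logarithm of the total Betti number takes the place of the projective dimension. It comes from a bound valid over every noetherian ring: a differential module or matrix factorization whose support has codimension $d$ has rank at least $\exp(\sqrt d)/(7\sqrt d)$. We give three applications to the Buchweitz--Greuel--Schreyer conjecture. The first is a superpolynomial bound for maximal Cohen--Macaulay modules over any hypersurface. The second shows that, in each fixed degree, the rank of every non-free graded maximal Cohen--Macaulay module is exponential in the codimension of the singular locus. The third gives the conjectured bound, up to a polynomial factor, for modules generated in one degree, and in particular for Ulrich modules.

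\section{\bf Introduction}

The New Intersection Theorem of Peskine and Szpiro \cite{PS} and Roberts \cite{R} bounds the codimension of the support of a finite free complex by its length. Yang \cite{Y} carried it over to a local DG-ring $A$ with bounded cohomology: if $X,Y$ are non-zero DG-modules with finitely generated cohomology, bounded above, and $\projdim_AX<\infty$, then
\begin{equation}
\lcdim_AY\le \lcdim_A(X\otimes_A^{\mathrm L}Y)+\projdim_AX.\tag{$\dag$}
\end{equation}
Such inequalities are expected to be the weak form of a statement about ranks: an object supported in codimension $d$ should have rank exponential in $d$.

For resolutions over rings containing a field, the total rank is at least $2^d$, by Walker \cite{W} and VandeBogert and Walker \cite{VW}. Avramov, Buchweitz and Iyengar \cite{ABI} proved the Intersection Theorem for differential modules with a free flag, and conjectured the bound $2^d$ for them too. Iyengar and Walker \cite{IW} disproved this outside characteristic $2$, while VandeBogert \cite{V} proved it for regular rings of characteristic $2$. For arbitrary complexes in characteristic $0$, and for differential modules without a flag, the published lower bounds that we know are linear in $d$.

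The same question for matrix factorizations dates from 1987. Let $f$ be an irreducible form whose singular locus has codimension $d$ in the ambient affine space. Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that a non-free graded maximal Cohen--Macaulay module $M$ over the hypersurface $f=0$ satisfies
\begin{equation}
\rank M\ge 2^{\lfloor (d-3)/2\rfloor}.\tag{$\ddag$}
\end{equation}
Quadrics attain this bound. Erman \cite{Er} proved the conjecture for generic polynomials over a purely transcendental field. For arbitrary $f$, even for cubics, the best bound that we know is the linear one of Bruns \cite{Br}.

All rings below are commutative and noetherian, and DG-rings are also non-positively graded. For a local DG-ring $(A,\bar\fm,\bar\kappa)$ we write $\mathrm D^-_{\mathrm f}(A)$ and $\mathrm D^{\mathrm b}_{\mathrm f}(A)$ for the derived categories of DG-modules with finitely generated cohomology that is bounded above, respectively bounded. For $X\in\mathrm D^-_{\mathrm f}(A)$ put
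\[
\lcdim_AX=\sup_i\{\dim\HH^i(X)+i\},\qquad
\beta(X)=\sum_i\dim_{\bar\kappa}\HH^i(\bar\kappa\otimes_A^{\mathrm L}X).
\]
The first invariant is due to Shaul \cite{Sh}. The second is finite exactly when $\projdim_AX$ is.

Section 2 collects facts on factorizations, on the bundles of Eisenbud and Schreyer, and on multiplicities.

Section 3 contains the main result (Theorem \ref{main}). Over any ring, if $m\times m$ matrices satisfy $\varphi\psi=\psi\varphi=f\cdot1$, where $f=0$ is allowed, and their support has a component of codimension $d\ge1$, then
\[
m\ \ge\ \frac{\exp(\sqrt d)}{7\sqrt d}.
\]
No grading, flag, regularity or hypothesis on the characteristic is needed. It follows that for non-zero $X\in\mathrm D^{\mathrm b}_{\mathrm f}(A)$ and $Y\in\mathrm D^-_{\mathrm f}(A)$ one has (Corollary \ref{dg})
\begin{equation}
\lcdim_AY\le \lcdim_A(X\otimes_A^{\mathrm L}Y)-\inf X+4\log^2(3\beta(X)).\tag{$\dag'$}
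\end{equation}
We also prove a finer inequality for graded factorizations (Theorem \ref{graded}).

Section 4 applies these results to $(\ddag)$. Proposition \ref{local} gives a superpolynomial bound over local hypersurfaces. If $f$ has degree $D$, then \emph{every} non-free graded maximal Cohen--Macaulay module satisfies
\[
\rank M\ \ge\ \frac{\exp((d-1)/(4D))}{\sqrt2\,d^{1/4}D^{5/4}}
\]
(Proposition \ref{expo}). So the exponential growth predicted by $(\ddag)$ holds in each degree. If $M$ is generated in one degree, we obtain the conjectured base $\sqrt2$ (Proposition \ref{narrow}), and if its relations also have degree $D/2$, we obtain $(\ddag)$ itself (Proposition \ref{exact}). We do not prove $(\ddag)$ in full, and we do not know whether $\exp(\sqrt d)$ can be replaced by $c^d$ with $c>1$ in Theorem \ref{main}.

The proofs follow the identity map of the factorization inside its endomorphism complex. It survives when small poles are allowed and becomes a boundary when large poles are allowed. Counting the classes that can kill it bounds the rank. Several ingredients are borrowed. Pairing complexes with bundles of prescribed cohomology is due to Eisenbud and Schreyer \cite{ES} and Eisenbud and Erman \cite{EE}, and these bundles are used on blow-ups in \cite{O}. Lemma \ref{contact} is a local form of the orthogonality estimate of \cite{BDPP}. The \v Cech argument is modelled on the proof of the Brian\c con--Skoda theorem in \cite{LT}. Chebyshev polynomials are used in a similar way in \cite{BEK} to bound orders of zeros.

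\section{\bf Preliminaries and some facts}

{\bf Factorizations.} A \emph{factorization} of $f\in R$ of \emph{size} $m$ is a pair of maps $\varphi:F_1\to F_0$ and $\psi:F_0\to F_1$ between free modules of rank $m$, such that $\varphi\psi=f\cdot1$ and $\psi\varphi=f\cdot 1$. We regard it as an odd endomorphism $\delta$ of $F=F_0\oplus F_1$. A differential module, that is, a free module $P$ with a square-zero endomorphism $\epsilon$, gives the factorization $(\epsilon,\epsilon)$ of $0$, of size $\rank P$.

We call $F$ \emph{contractible} if $1=\delta h+h\delta$ for some odd $h$. Its \emph{support} $\Supp F$ is the set of primes $\fp$ such that $F\otimes\kappa(\fp)$ is not contractible. Supports commute with base change.

\begin{lem}\label{supp}
$\Supp F$ is the closed set defined by $\mathfrak d(F)=\sum_{a+b=m}I_a(\varphi)I_b(\psi)$, where $I_a$ is the ideal of $a\times a$ minors. If $\fp\notin\Supp F$, then $F_\fp$ is contractible.
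\end{lem}
\begin{proof}
Over a field, $F$ is contractible if and only if $\rank\varphi+\rank\psi\ge m$. This gives the first claim. For the second, lift a contraction of $F\otimes\kappa(\fp)$ to an odd map $h$ of $F_\fp$. Then $\theta=\delta h+h\delta$ is invertible and commutes with $\delta$, so $h\theta^{-1}$ is a contraction.
\end{proof}

For $i\in\mathbb Z$ let $C_i$ be the module of endomorphisms of $F$ having the parity of $i$. It is free of rank $2m^2$. Composition and the differential
\[
\partial\alpha=\delta\alpha-(-1)^i\alpha\delta\qquad(\alpha\in C_i)
\]
make $C=C(F)$ an associative DG-algebra, with unit $1\in C_0$. If $F$ is contractible, so is $C$. If $h_i\in C_1$ and $\partial h_i=g_i\cdot1$ for scalars $g_i$, then the Leibniz rule gives
\begin{equation}\label{leib}
\partial(h_{i_0}\cdots h_{i_j})=\sum_{l=0}^j(-1)^lg_{i_l}\,h_{i_0}\cdots\widehat{h_{i_l}}\cdots h_{i_j}.
\end{equation}

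\medskip
{\bf The bundles of Eisenbud and Schreyer.} Let $\kappa$ be an algebraically closed field and $n\ge1$. Multiplication of binary linear forms defines a finite flat map $\pi:(\PP^1)^n\to\PP^n$ with $\pi^*\cO(1)=\cO(1,\dots,1)$. For $z\in\mathbb Z^n$ consider, as in \cite[Theorem 6.1]{ES}, the vector bundle
\[
\cP_z=\pi_*\cO(z_1-1,\dots,z_n-1).
\]
For $z\in\mathbb R^n$ put $p_z(t)=\prod_i(z_i-t)$ and $\iota_z(t)=\#\{i\mid z_i<t\}$. We write $h(-)$ for the total dimension of sheaf cohomology.

\begin{lem}\label{bundle}
Let $z\in\mathbb Z^n$ and $t\in\mathbb Z$.

$(1)$ The cohomology of $\cP_z(-t)$ lies in degree $\iota_z(t)$ and has dimension $|p_z(t)|$.

$(2)$ Fix a coherent sheaf $\mathcal G$ on $\PP^n$ of generic rank $r$, and $c>0$. Then, uniformly for all $z,t$ with $|z_i-t|\le ck$, as $k\to\infty$ one has
\[
h(\mathcal G\otimes\cP_z(-t))\le r\,|p_z(t)|+O(k^{n-1}).
\]
\end{lem}
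\begin{proof}
(1) is the K\"unneth formula.

(2) The left side equals $h(\pi^*\mathcal G\otimes\cO(a))$ with $a_i=z_i-t-1$. If a coherent sheaf $\mathcal H$ on $(\PP^1)^n$ has dimension $s$, then $h(\mathcal H\otimes\cO(a))=O(k^s)$. Indeed, changing one $a_i$ by $1$ changes this number by at most the corresponding number for the restriction of $\mathcal H$ to a general fibre of the $i$th projection, and we can use induction on $s$. Now choose an injection $\cO(-l,\dots,-l)^r\to\pi^*\mathcal G$ whose cokernel has dimension less than $n$.
\end{proof}

{\bf Models and multiplicities.} In the rest of this section $(R,\fm)$ is a complete normal local domain of dimension $d\ge2$ containing its algebraically closed residue field $\kappa$. A \emph{model} is the normalized blow-up $W$ of $\fm\fc$, for some $\fm$-primary ideal $\fc$. The components $E_v$ of its closed fibre are prime divisors, indexed by their valuations $v$. We call these the valuations of $W$.

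Let $\fa$ be an $\fm$-primary ideal with $\fa\cO_W=\cO_W(-E)$ invertible, and let $x_1,\dots,x_d$ generate a minimal reduction of $\fa$. They define a map $\xi:W\to\PP^{d-1}_\kappa$ with $\xi^*\cO(1)=\cO_W(-E)$. Let $d_v\ge0$ be the degree of $E_v\to\PP^{d-1}$. It is positive exactly for the Rees valuations of $\fa$. The degree formulas of Rees \cite{Re,RS}, written with intersection numbers on $W$, say that
\begin{equation}\label{rees}
e(\fa^{[d-1]},\fc)=\sum_vd_v\,v(\fc),\qquad e(\fa;R/gR)=\sum_vd_v\,v(g)
\end{equation}
for $\fm$-primary $\fc$ and $0\ne g\in\fm$. Here the left side of the first formula is a mixed multiplicity. In particular $e(\fa)=\sum_vd_v\,v(\fa)$.

We use two further theorems. By Rees \cite[Chapter 9]{HS}, there is a $c$ with $\overline{\fa^l}\subseteq\fa^{l-c}$ for all $l\ge c$. By Cutkosky \cite{C}, if $\fb_j$ are $\fm$-primary ideals with $\fb_i\fb_j\subseteq\fb_{i+j}$, then the following limits exist and are equal:
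\begin{equation}\label{vol}
\lim_j\ d!\,\ell(R/\fb_j)/j^d=\lim_j\ e(\fb_j)/j^d.
\end{equation}

\begin{lem}\label{contact}
Let $\fc_1,\fc_2$ be $\fm$-primary ideals that are invertible on a model $W_0$, and put $b(v)=v(\fc_1)-v(\fc_2)$. Assume that $b(v)>0$ for all valuations of $W_0$. For every $0<\varepsilon<1$ there are an integer $N\geq1$, an $\fm$-primary ideal $\fa$, and a model $W$ over $W_0$ on which $\fa$ is invertible, such that:

$(1)$ $Nb(v)\le v(\fa)$ for all valuations $v$ of $W$;

$(2)$ the set $\Sigma$ of those $v$ with $d_v>0$ and $Nb(v)\ge(1-\varepsilon)v(\fa)$ satisfies
\[
\sum_{v\in\Sigma}d_v\,v(\fa)\ge(1-\varepsilon)e(\fa).
\]
\end{lem}
\begin{proof}
Let $B=\sum_v b(v)E_v$, a Cartier divisor on $W_0$, and let $\fb_j=\Gamma(W_0,\cO(-jB))$. These are $\fm$-primary ideals of $R$ containing $\fc_1^j$. Let $\gamma$ be the limit \eqref{vol}. There is a $c_0>0$ with $b(v)\ge c_0v(\fm)$ for the valuations of $W_0$. So $\fb_j\subseteq\overline{\fm^{\lfloor c_0j\rfloor}}$, and $\gamma>0$.

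Take $\fa=\fb_N$, and let $W$ be a model over $W_0$ on which $\fa$ is invertible. Then (1) holds. Put
\[
e_N=e(\fa)/N^d,\qquad e'_N=N^{-d}\sum_vd_v\,Nb(v).
\]
Then $e'_N\le e_N$ and $e_N\to\gamma$. It is enough to prove that $e_N'\to\gamma$. For then $\sum_vd_v(v(\fa)-Nb(v))\le\varepsilon^2e(\fa)$ when $N$ is large, which implies (2).

Fix $N$ and a rational number $0<s<1$. Choose $g\in\fc_2$ with $v(g)=v(\fc_2)$ for all valuations of $W$. Let $j$ be such that $i=sj$ and $l=(1-s)j/N$ are integers, and put $J=\fa^l\fc_1^i$. If $0\le r\le i$ and $y\in(J:g^r)$, then for all valuations of $W$ we have
\[
v(y)\ \ge\ l\,v(\fa)+i\,b(v)\ \ge\ j\,b(v).
\]
So $(J:g^r)$ lies in $\fb_j$ and in $\overline{\fa^l}\subseteq\fa^{l-c}$. The exact sequences
\[
0\to R/(J:g^{r+1})\xrightarrow{\ g\ }R/(J:g^r)\to R/((J:g^r)+gR)\to0\qquad(0\le r<i)
\]
now give
\[
\ell(R/\fb_j)\le\ell(R/\fa^l\fc_1^i)-i\cdot\ell(R/(\fa^{l-c}+gR)).
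\]
Multiply by $d!/j^d$ and let $j\to\infty$. This yields
\[
\gamma\le\sum_{a=0}^d\binom da(1-s)^{d-a}s^a\,\frac{e(\fa^{[d-a]},\fc_1^{[a]})}{N^{d-a}}-ds(1-s)^{d-1}\frac{e(\fa;R/gR)}{N^{d-1}}.
\]
As $\fc_1^N\subseteq\fa$, each fraction in the sum is at most $e(\fc_1)$. Applying \eqref{rees} to the term $a=1$ and to the last term, we get
\[
\gamma\le(1-s)^de_N+ds(1-s)^{d-1}e'_N+2^de(\fc_1)s^2 .
\]
Letting first $N\to\infty$ and then $s\to0$ shows that $\liminf e'_N\ge\gamma$.
\end{proof}

\section{\bf The rank version of the Intersection Theorem}

We start with the main theorem.

\begin{thm}\label{main}
Let $R$ be a ring and $F$ a factorization of size $m$ of some $f\in R$. If a minimal prime of $\Supp F$ has height $d\ge1$, then
\[
m\ge\frac{\exp(\sqrt d)}{7\sqrt d}.
\]
If $R$ contains a field, then $7$ can be replaced by $4$.
\end{thm}
\begin{proof}
\emph{Step 1: reductions.} After localizing, $(R,\fm)$ is local of dimension $d$ and $\Supp F=\{\fm\}$. Then $m\ge1$, which settles $d=1$. If $R$ contains no field and has residue characteristic $p$, then $R/pR$ contains a field and has dimension $d$ or $d-1$. Since $\frac14\exp(\sqrt{d-1}-\sqrt d)>\frac17$ for $d\ge2$, it suffices to prove the second claim, with $d\ge2$.

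By Lemma \ref{supp}, the hypothesis says that $\mathfrak d(F)$ has the same radical as a system of parameters. This condition and $\varphi\psi=\psi\varphi=f\cdot1$ amount to finitely many polynomial equations over $\mathbb Z$ in the parameters and in other ring elements. Hochster's finiteness theorem \cite[Theorem 8.4.1]{BH} states that if such equations have a solution, with a system of parameters, in a $d$-dimensional local ring containing a field, then they have one in a $d$-dimensional local ring of prime characteristic. We then complete, enlarge the residue field, factor out a minimal prime of maximal dimension, and normalize. Thus we may assume that $R$ is a complete normal domain of characteristic $p>0$ containing its algebraically closed residue field $\kappa$. Put $n=d-1$.

\emph{Step 2: the order of the identity.} Let $C=C(F)$. Let $\rho$ be the rank of $\partial_1:C_1\to C_0$, and put $I_j=I_j(\partial_1)$. The complex $C$ is split exact on the punctured spectrum, so $I_0,\dots,I_\rho$ contain a power of $\fm$. For a discrete valuation $v$ of the fraction field centred at $\fm$, with ring $V$, put
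\[
b(v)=v(I_\rho)-v(I_{\rho-1}).
\]
This is the largest valuation of a non-zero elementary divisor of $\partial_1\otimes V$. The module $\HH_0(C\otimes V)$ is the torsion submodule of the cokernel of $\partial_1\otimes V$, so its annihilator has valuation $b(v)$. It is also a ring, so it has the same annihilator as its unit. Moreover $b(v)>0$, because $F\otimes V$ is not contractible.

For a power $q$ of $p$, let $C^{[q]}$ be the base change of $C$ along $r\mapsto r^q$. It is the endomorphism complex of the base change of $F$, and the elementary divisors are raised to the $q$th power. Hence, for $y\in V$,
\begin{equation}\label{order}
y\cdot1\text{ is a boundary in }C^{[q]}\otimes V\iff v(y)\ge q\,b(v).
\end{equation}

Let $W_0$ be a model on which $I_1,\dots,I_\rho$ are invertible. Fix $0<\varepsilon<1$ and apply Lemma \ref{contact} to $\fc_1=\fm I_\rho$ and $\fc_2=\fm I_{\rho-1}$. We obtain $N,\fa,W,\Sigma$, and with them $E$, $x_1,\dots,x_d$ and $\xi$. On $W$, the Cartier divisor $B=\sum_vb(v)E_v$ satisfies $NB\le E$. Write $e=e(\fa)$ and $e'=\sum_{v\in\Sigma}d_v\,v(\fa)\geq(1-\varepsilon)e$.

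\emph{Step 3: local contractions.} The scheme $W$ is projective over $R$ and its closed fibre has dimension $d-1$. So some ample line bundle has $d$ sections without common zero, and $W$ is covered by $d$ affine open sets $U_1,\dots,U_d$.

Over each local ring of $W$ all the ideals $I_j$ are principal. Row and column operations therefore bring $\partial_1$ to the form $\mathrm{diag}(t_1,\dots,t_\rho,0,\dots,0)$ with $t_1\mid\cdots\mid t_\rho$, and $t_\rho$ is a local equation of $B$. The class of $1$ in the cokernel is torsion, so $t_\rho$ kills it. As $U_i$ is affine, there is an element of $C_1\otimes\Gamma(U_i,\cO(B))$ with boundary $1$. Raising its entries to the $q$th power gives
\[
h_i\in C^{[q]}_1\otimes\Gamma(U_i,\cO(qB))\qquad\text{with}\qquad\partial h_i=1.
\]

For a quasi-coherent sheaf $\cL$ on $W$, let $K(\cL)$ be the total complex of the tensor product of $C^{[q]}$ with the alternating \v Cech complex of $\cL$ for this cover. We place $C_i^{[q]}$ in cohomological degree $-i$. The functor $K$ is exact.

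For $0\le j<d$, let $c^j$ be the \v Cech $j$-cochain with value $h_{i_0}\cdots h_{i_j}$ at $i_0<\dots<i_j$. By \eqref{leib}, $\partial c^0=1$, and $\partial c^j$ is the \v Cech differential of $c^{j-1}$ for $j\ge1$. So a suitable sum $\sum_j\pm c^j$ has total differential $1$. Put $k=\lceil q/N\rceil$. The poles of this sum are bounded by $dqB\le dkE$. Thus
\begin{equation}\label{dead}
1\text{ is a coboundary in }K(\cO_W(dkE)).
\end{equation}

\emph{Step 4: an upper bound.} Fix positive real numbers $\zeta_1,\dots,\zeta_n$. Put $z_i=\lceil k\zeta_i\rceil$ and
\[
\cL_t=\xi^*\cP_z\otimes\cO_W(tE),\qquad\text{so that}\qquad\cL_t/\cL_{t-1}\cong\xi^*(\cP_z(-t))|_E.
\]
Consider the map
\[
u:\Gamma(W,\cL_0)\to\HH^0(K(\cL_0)),\qquad s\mapsto[1\otimes s].
\]
By \eqref{dead}, its image maps to zero in $\HH^0(K(\cL_{dk}))$. So this image is a subquotient of $\HH^{-1}(K(\cL_{dk}/\cL_0))$. Filter this complex by the sheaves $\cL_t$ and by the terms of $C^{[q]}$, each of which has rank $2m^2$. We get
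\[
\dim_\kappa\operatorname{im}u\le2m^2\sum_{t=1}^{dk}h(\cL_t/\cL_{t-1}).
\]
The scheme $E$ is projective over $\kappa$ of dimension $n$. Hence $\xi_*\cO_E$ has generic rank $\sum_vd_v\,v(\fa)=e$, and the higher direct images have generic rank $0$. These sheaves do not depend on $q$. The Leray spectral sequence and Lemma \ref{bundle}(2) give
\begin{equation}\label{upper}
\dim_\kappa\operatorname{im}u\le2m^2e\sum_{t=1}^{dk}|p_z(t)|+O(k^{d-1}).
\end{equation}

\emph{Step 5: a lower bound.} Let $L=\kappa(x_2/x_1,\dots,x_d/x_1)$ be the function field of $\PP^n$. For $v\in\Sigma$, the valuation ring $V_v$ contains $L$, and $\fa V_v=x_1V_v$. The ring $\Lambda=\prod_{v\in\Sigma}V_v/x_1V_v$ has dimension $e'$ over $L$.

Let $T$ be the normalization of $R[x_2/x_1,\dots,x_d/x_1]$. Then $T/x_1T$ is finite over $\kappa[x_2/x_1,\dots,x_d/x_1]$. Its generic fibre is the product of the rings $V_v/x_1V_v$ over all Rees valuations of $\fa$, so $T$ spans $\Lambda$ over $L$. Hence there are $c\geq0$ and $y_1,\dots,y_{e'}\in\overline{\fa^c}$, independent of $q$, such that the elements $y_a/x_1^c$ form an $L$-basis of $\Lambda$.

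Put $\theta=\lfloor(1-\varepsilon)(k-1)\rfloor$. For $v\in\Sigma$ we have $v(x_1^\theta)\le q\,b(v)$. Suppose that $u(s)=0$. The component of \v Cech degree $0$ of a primitive shows that $1\otimes s$ is a boundary in the stalk of $C^{[q]}\otimes\cL_0$ at each $v$. So \eqref{order} gives
\begin{equation}\label{div}
s\in x_1^\theta\,\cL_{0,v}\qquad\text{for all }v\in\Sigma.
\end{equation}

Now consider the sections
\[
s=\sum_{t=0}^{\theta-c-1}\ \sum_{a=1}^{e'}y_a\,\xi^*\sigma_{a,t},\qquad\sigma_{a,t}\in\Gamma(\PP^n,\cP_z(t)).
\]
The terms with index $t$ lie in $\cL_{-t-c}\subseteq\cL_0$. Suppose that some $\sigma_{a,t}$ is non-zero, and take the least such $t$. The image of $s/x_1^{t+c}$ in $\Lambda\otimes_L(\cP_z)_L$ is $\sum_a(y_a/x_1^c)\otimes(\sigma_{a,t}/x_1^t)$, which is non-zero. Since $t+c<\theta$, condition \eqref{div} fails, and $u(s)\ne0$. By Lemma \ref{bundle}(1),
\begin{equation}\label{lower}
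\dim_\kappa\operatorname{im}u\ge e'\sum_{t=0}^{\theta-c-1}p_z(-t).
\end{equation}

\emph{Step 6: the choice of $\zeta$.} Compare \eqref{upper} with \eqref{lower} and divide by $ek^d$. Letting $q\to\infty$ and then $\varepsilon\to0$, we obtain
\[
\int_0^1p_\zeta(-\tau)\,d\tau\le2m^2\int_0^d|p_\zeta(\tau)|\,d\tau .
\]
Let $T_j$ and $U_j$ be the Chebyshev polynomials of the first and second kind. Take $\zeta_i=\frac d2(1-\cos\frac{i\pi}d)$, so that $p_\zeta(\tau)$ is a positive multiple of $U_{d-1}(1-2\tau/d)$. Since $T_d'=dU_{d-1}$ and $\int_{-1}^1|U_{d-1}|=2$, the inequality becomes
\[
\tfrac12\bigl(T_d(1+2/d)-1\bigr)\le2m^2d.
\]
The left side equals $\sinh^2\eta$, where $\eta=d\operatorname{arsinh}(1/\sqrt d)\ge\sqrt d-1/(6\sqrt d)$. For $d\ge2$ this gives $\sinh\eta\ge0.4\exp(\sqrt d)$. Therefore
\[
m\ge\frac{\sinh\eta}{\sqrt{2d}}\ge\frac{\exp(\sqrt d)}{4\sqrt d}.\qedhere
\]
\end{proof}

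The theorem applies to all finite free differential modules, with or without a flag. For DG-modules it gives the following companion to $(\dag)$.

\begin{cor}\label{dg}
Let $A$ be a local DG-ring. Let $0\not\simeq X\in\mathrm D^{\mathrm b}_{\mathrm f}(A)$ with $\beta(X)<\infty$, and let $0\not\simeq Y\in\mathrm D^-_{\mathrm f}(A)$. Then
\[
\lcdim_AY\le \lcdim_A(X\otimes_A^{\mathrm L}Y)-\inf X+4\log^2(3\beta(X)).
\]
\end{cor}
\begin{proof}
Put $H=\HH^0(A)$. The complex $H\otimes^{\mathrm L}_AX$ has a minimal free resolution $G$ over $H$ of total rank $\beta(X)$. By Nakayama's lemma, $\Supp G=\Supp X$.

Choose a prime $\fp$ with $\lcdim_AY=\dim H/\fp+\sup Y_\fp$. Choose $\fq\supseteq\fp$ in $\Supp X$ with $s=\dim H/\fq$ maximal. Nakayama's lemma also gives
\[
\lcdim_A(X\otimes^{\mathrm L}_AY)\ge s+\sup X_\fq+\sup Y_\fq\ge s+\inf X+\sup Y_\fp.
\]
So it suffices to show that $\dim H/\fp-s\le4\log^2(3\beta(X))$. We may assume that the left side is positive.

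Factor out from $H/\fp$ a system of $s$ parameters for the support of $G\otimes H/\fp$, and then a minimal prime of maximal dimension. This gives a local domain $R$ of dimension $d\ge\dim H/\fp-s$, over which $G\otimes R$ is supported at the closed point. The complex $G\otimes R$ is generically exact, so its even and odd parts both have rank $\beta(X)/2$, and they form a factorization of $0$. As $\exp(\sqrt d/2)\ge\frac12\exp(1)\sqrt d$, Theorem \ref{main} yields
\[
\beta(X)\ge\frac{2\exp(\sqrt d)}{7\sqrt d}\ge\frac13\exp(\sqrt d/2).\qedhere
\]
\end{proof}

For graded factorizations the degrees of the generators can replace pole orders, and the method gives more. Let $S=\kappa[x_1,\dots,x_d]$, with $\kappa$ algebraically closed and $d=n+1\ge2$. A \emph{minimal graded factorization of degree $D$} consists of maps
\[
F_0(-D)\xrightarrow{\ \psi\ }F_1\xrightarrow{\ \varphi\ }F_0
\]
of degree $0$ between graded free modules, with entries in $(x_1,\dots,x_d)$, which factor a form of degree $D$ (possibly $0$). Put $F_{i+2}=F_i(-D)$. Then
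\[
C_i=\mathrm{Hom}(F_0,F_i)\oplus\mathrm{Hom}(F_1,F_{i+1})
\]
is graded, $C_{i+2}=C_i(-D)$, and the product and differential of $C$ have degree $0$. Write $C_i=\bigoplus_tS(-t)^{\beta_{i,t}}$, so that $\sum_t\beta_{i,t}=2m^2$ for every $i$.

\begin{thm}\label{graded}
Let $F\ne0$ be a minimal graded factorization of degree $D$. Assume that there is a regular sequence $g_1,\dots,g_d$ of forms of degree $D$ such that each $g_i\cdot1$ is a boundary in $C$. Then for all positive real numbers $z_1,\dots,z_n$ one has
\[
p_z(0)\le\sum_{t=1}^{dD}\beta_{\iota_z(t)+1,\,t}\,|p_z(t)|.
\]
\end{thm}
\begin{proof}
Both sides are continuous in $z$, because $\iota_z(t)$ changes only where $p_z(t)=0$. So we may assume that $z$ is rational. The substitution $x_i\mapsto x_i^N$ multiplies all degrees by $N$, so we may assume that $z$ is integral.

Let $C^{\le t}$ be the subcomplex spanned by the generators of degree at most $t$. By minimality, $C^{\le t}/C^{\le t-1}$ has zero differential. For a complex $G$ of graded free modules, let $\mathbb H^j(G)$ be the hypercohomology of $\widetilde G\otimes\cP_z$ on $\PP^n$, computed with a finite \v Cech complex.

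The cycle $1$ gives a map $u:\Gamma(\cP_z)\to\mathbb H^0(C^{\le0})$. It is injective, since $1$ is part of a basis of $C_0^{\le0}/C_0^{\le-1}$.

Choose $h_i\in C_1$ of degree $D$ with $\partial h_i=g_i\cdot1$. By \eqref{leib}, the ordered products of the $h_i$ define a chain map from the Koszul complex on $g_1,\dots,g_d$ to $C^{\le dD}$, which sends $1$ to $1$. This Koszul complex is exact on $\PP^n$. Hence the image of $u$ maps to zero in $\mathbb H^0(C^{\le dD})$, and
\[
p_z(0)=\dim\Gamma(\cP_z)\le\dim\mathbb H^{-1}(C^{\le dD}/C^{\le0})\le\sum_{t=1}^{dD}\sum_i\beta_{i,t}\dim\HH^{i-1}(\cP_z(-t)).
\]
Now apply Lemma \ref{bundle}(1).
\end{proof}

\section{\bf Applications}

We now turn to the Buchweitz--Greuel--Schreyer conjecture. By Eisenbud \cite{Ei}, a maximal Cohen--Macaulay module $M$ over a local or graded hypersurface $f=0$ is the cokernel of a factorization of $f$ whose size is the minimal number of generators $\mu(M)$. The support of this factorization is the non-free locus of $M$.

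The first application needs no grading.

\begin{prop}\label{local}
Let $Q$ be a regular local ring and $R=Q/(f)$ a domain whose singular locus has codimension $d$ in $\operatorname{Spec}Q$. Every non-free maximal Cohen--Macaulay $R$-module $M$ satisfies
\[
e(R)\rank M\ge\mu(M)\ge\frac{\exp(\sqrt d)}{7\sqrt d}.
\]
\end{prop}
\begin{proof}
The first inequality is the standard bound $\mu(M)\le e(M)$. The non-free locus of $M$ is a non-empty subset of the singular locus, and $\exp(\sqrt d)/\sqrt d$ increases for $d\ge1$. So the second inequality follows from Theorem \ref{main}.
\end{proof}

From now on $f$ is an irreducible form of degree $D\ge2$ in a polynomial ring over an arbitrary field. We let $d\ge2$ be the height of the ideal $J_f$ generated by $f$ and its partial derivatives. We let $M$ be a non-free graded maximal Cohen--Macaulay module over the hypersurface $f=0$.

Discarding free summands only lowers the rank and removes generators, so we assume that $M$ has none. Its factorization $F$ is then minimal. Since $\det\varphi$ is a non-zero scalar multiple of $f^{\rank M}$, the size $m$ of $F$ satisfies
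\begin{equation}\label{size}
m\le\deg\det\varphi=D\rank M.
\end{equation}

The element $f\cdot1$ is the boundary of $\varphi\in C_1$. Differentiating $\delta^2=f\cdot1$ shows that the partial derivatives of $f$ also act as boundaries. Extend the field to its algebraic closure, and restrict to a $d$-dimensional linear subspace meeting $V(J_f)$ only at the origin. This preserves $m$ and the numbers $\beta_{i,t}$. The restriction of $J_f$ has finite colength and is generated in degrees at most $D$, so it contains a regular sequence of $d$ forms of degree $D$. Thus Theorem \ref{graded} applies.

The second application shows that the growth in $(\ddag)$ is exponential for every $D$.

\begin{prop}\label{expo}
Every such module $M$ satisfies
\[
\rank M\ge\frac{\exp((d-1)/(4D))}{\sqrt2\,d^{1/4}D^{5/4}}.
\]
\end{prop}
\begin{proof}
Put $N=dD$ and $n=d-1$. Let $\tau_n$ be the discrete Chebyshev polynomial
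\[
\tau_n(x)=n!\,\Delta^n\Bigl[\binom xn\binom{x-N}n\Bigr],
\]
where $\Delta$ is the forward difference. By \cite[\S2.8]{Sz}, these polynomials are orthogonal on $\{0,\dots,N-1\}$. So $\tau_n$ has $n$ real zeros in $(0,N-1)$. Its norm, given there, and its value at $-1$, read off from the definition, are
\[
\sum_{x=0}^{N-1}\tau_n(x)^2=\frac N{2n+1}\prod_{j=1}^n(N^2-j^2),\qquad|\tau_n(-1)|=\prod_{j=1}^n(N+j).
\]

Let $z_1,\dots,z_n$ be the zeros of $\tau_n(t-1)$. In Theorem \ref{graded}, group the terms according to the $d$ possible values of $\iota_z(t)$. Each group contributes at most $2m^2$ times its largest value of $|p_z(t)|$. By the Cauchy--Schwarz inequality,
\[
p_z(0)^2\le4m^4d\sum_{t=1}^Np_z(t)^2.
\]
Since $2n+1\ge d$ and $\log\frac{N+j}{N-j}\ge2j/N$, it follows that
\[
4m^4\ge\frac1N\prod_{j=1}^n\frac{N+j}{N-j}\ge\frac1{dD}\exp\Bigl(\frac{d-1}D\Bigr).
\]
Now use \eqref{size}.
\end{proof}

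The third application recovers the base $\sqrt2$ of $(\ddag)$ when the degrees of the generators are not too far apart.

\begin{prop}\label{narrow}
Assume that the degrees of the minimal generators of $M$ lie in an interval of length $w$, and put $\omega=\lceil2w/D\rceil+2$. Then
\[
\rank M\ge\frac{2^{d/2}}{D\sqrt{2d+2}\,(d^5D)^{\omega/2}}.
\]
In particular, if $M$ is generated in one degree, then $\rank M\ge2^{d/2}/(\sqrt{2d+2}\,d^5D^2)$.
\end{prop}
\begin{proof}
By \eqref{size}, it suffices to prove that $2m^2\ge2^d/((d+1)(d^5D)^\omega)$. Put $a=\lfloor d/2\rfloor$ and $\sigma=D/2$. We may assume that $\omega<a$, since otherwise the right side is less than $1$.

After a shift, the generators of $F_0$ have degrees in $[0,w]$. Before restriction to a subspace, $\varphi$ has no zero column and $\psi$ has no zero row. So the generators of $F_1$ have degrees in $(0,w+D)$. Hence $\beta_{i,t}\ne0$ implies $|t-i\sigma|\le w+D\le\omega\sigma$. Choose the non-decreasing sequence
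\[
z_i=\begin{cases}1&1\le i\le\omega,\\ (i-\omega)\sigma&\omega<i<a,\\ (i+1+\omega)\sigma&a\le i\le d-1.\end{cases}
\]

Let $t\ge1$ and $\beta_{i,t}\ne0$. If $1\le i<a$, then $t\ge z_i$, so either $p_z(t)=0$ or $\iota_z(t)\ge i$. If $a<i\le d$, then $t\le z_{i-1}$, so $\iota_z(t)\le i-2$. Thus only $C_a$ contributes in Theorem \ref{graded}. It follows that $2m^2\ge p_z(0)/|p_z(t)|$ for some $t$ with $|t-a\sigma|\le\omega\sigma$. For such $t$,
\begin{align*}
\frac{p_z(0)}{|p_z(t)|}&\ge(d\sigma)^{-\omega}\prod_{i=\omega+1}^{a-1}\frac{i-\omega}{a+2\omega-i}\ \prod_{i=a+1}^d\frac{i+\omega}{i-a+2\omega}\\
&=(d\sigma)^{-\omega}\binom{a+\omega-1}{2\omega}^{-1}\binom{d-a+2\omega}{2\omega}^{-1}\binom{d+\omega}{a+\omega}.
\end{align*}
The product of the first two binomial coefficients is at most $d^{2\omega}(2d)^{2\omega}/((2\omega)!)^2\le d^{4\omega}$. The third is at least $\binom da\ge2^d/(d+1)$.
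\end{proof}

When all entries of the factorization have the same degree, the polynomial factor disappears.

\begin{prop}\label{exact}
Assume that $F_0$ is generated in degree $0$ and $F_1$ in degree $\sigma=D/2$. Then $(\ddag)$ holds, that is, $\rank M\ge2^{\lfloor(d-3)/2\rfloor}$.
\end{prop}
\begin{proof}
Here $\rank M=m/2$ and $C_i=S(-i\sigma)^{2m^2}$. The sheafification of $C$ on $\PP^n$ is locally split exact. The bundles $Z_i=(\ker\partial_i)(i\sigma)$ satisfy $Z_{i+2}\cong Z_i$, and fit into exact sequences
\begin{equation}\label{syz}
0\to Z_i\to\cO^{2m^2}\to Z_{i-1}(\sigma)\to0.
\end{equation}
Let $z=(\sigma,2\sigma,\dots,n\sigma)$. Each $Z_i$ has a left resolution by sums of $\cO(-\sigma),\cO(-2\sigma),\dots$, and $\cP_z(-l\sigma)$ has no cohomology for $1\le l\le n$. So $Z_i\otimes\cP_z$ has no higher cohomology.

Put $\chi_i(t)=\chi(Z_i\otimes\cP_z(-t\sigma))$ and $P(t)=\prod_{j=1}^n(j-t)$. Then $\chi_1(0)\ge0$. The section $1$ of $Z_0$ gives $\chi_0(0)\ge\dim\Gamma(\cP_z)=\sigma^nn!$. By \eqref{syz}, the polynomial $\chi=\chi_0+\chi_1$ satisfies
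\[
\chi(t)+\chi(t+1)=4m^2\sigma^nP(t+1).
\]
With $\nabla P(t)=P(t)-P(t+1)$, the solution is $\chi=4m^2\sigma^n(1-\sum_{j=0}^n2^{-j-1}\nabla^j)P$. As $\nabla^jP(0)=n!$ for $0\le j\le n$, we find that
\[
\chi_0(0)+\chi_1(0)=4m^2\sigma^nn!/2^d.
\]
Hence $m^2\ge2^{d-2}$, which is the claim for even $d$.

Let $d$ be odd. By \eqref{syz}, $\mathrm{ch}(Z_0)-\mathrm{ch}(Z_1)$ is invariant under twisting by $\cO(\sigma)$, so it is concentrated in degree $n$. The complex $C$ is self-dual, so $Z_i^\vee\cong Z_{i-1}(\sigma)$. Thus $\mathrm{ch}(Z_i)+\mathrm{ch}(Z_i^\vee)=2m^2$, and $\mathrm{ch}_n(Z_i)=0$ because $n$ is even. It follows that $\chi_0=\chi_1$, and so $m^2\ge2^{d-1}$.
\end{proof}

We close with the geometric form of these results.

\begin{cor}
Fix $D\ge2$. Let $H\subset\PP^{d-1}$ be a smooth hypersurface of degree $D$ over an algebraically closed field, with $d\ge4$. Every arithmetically Cohen--Macaulay bundle on $H$ that is not a sum of twists of $\cO_H$ has rank at least $\exp(d/(4D)-O(\log d))$. Every Ulrich bundle on $H$ has rank at least $2^{d/2-O(\log d)}$. The implied constants depend only on $D$.
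\end{cor}
\begin{proof}
The ideal $J_f$ has height $d$. The module of twisted global sections of the bundle is a non-free graded maximal Cohen--Macaulay module. For an Ulrich bundle it is generated in one degree. Apply Propositions \ref{expo} and \ref{narrow}.
\end{proof}

\end{document}
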